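\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{booktabs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sep}{\mathfrak{S}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{The Singer--Wermer conjecture for Jordan algebras and triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every derivation of a complex Jordan--Banach algebra, continuous or not, is shown to leave each primitive ideal invariant. More generally, in a Banach--Jordan triple system every ideal with semisimple quotient is invariant under all derivations. Consequences for Jordan derivations and for graded Banach--Lie algebras follow.
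\end{abstract}

\maketitle

\section{Introduction and background}

A derivation of a complete normed algebra may be discontinuous, and one would like to know how much of the theory of continuous derivations survives when it is. The standard test is the invariance of primitive ideals. For continuous derivations this goes back to I.~M.~Singer and J.~Wermer \cite{SW} in the commutative case and to A.~M.~Sinclair \cite{Si69} in general. All spaces in this paper are complex, and all derivations are linear.

\begin{theorem}[Singer--Wermer, Sinclair]
\label{thm:sinclair}
A continuous derivation of a Banach algebra leaves every primitive ideal invariant.
\end{theorem}

The assertion that continuity is superfluous is known as the Singer--Wermer conjecture. B.~E.~Johnson and Sinclair \cite{JS} proved in 1968 that derivations of semisimple Banach algebras are continuous. Twenty years later M.~P.~Thomas \cite{Th88} settled the commutative case of the conjecture, and in \cite{Th93} he restricted the possible exceptions in the noncommutative case. See \cite{Ma} for a survey.

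\begin{theorem}[Thomas]
Let \(D\) be a derivation of a Banach algebra \(A\).
\begin{enumerate}[(i)]
\item If \(A\) is commutative, then \(D(A)\subseteq\Rad A\).
\item In general \(D\) leaves invariant all but finitely many primitive ideals of \(A\).
\end{enumerate}
\end{theorem}

Radicals and primitive ideals also make sense for Jordan algebras \cite{Mc,HM}. In 1996 A.~R.~Villena \cite{Vi96} carried the noncommutative results over to this setting; see also \cite{Vi01}, and \cite{FMZ} for Jordan pairs.

\begin{theorem}[Villena]
\label{thm:villena}
Let \(D\) be a derivation of a Jordan--Banach algebra \(J\).
\begin{enumerate}[(i)]
\item If \(J\) is semisimple, then \(D\) is continuous.
\item In general \(D\) leaves invariant all but finitely many primitive ideals of \(J\).
\end{enumerate}
\end{theorem}

Table~\ref{tab} summarizes the published results known to us.

\begin{table}[ht]
\centering
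\begin{tabular}{lcc}
\toprule
The algebra is & All but finitely many primitive ideals & All primitive ideals\\
\midrule
commutative and associative & contained in \cite{Th88} & Thomas 1988\\
associative & Johnson--Sinclair 1968, Thomas 1993 & ---\\
Jordan & Villena 1996 & ---\\
\bottomrule
\end{tabular}
\medskip
\caption{Invariance under derivations that are not assumed continuous.}
\label{tab}
\end{table}

Our purpose is to complete the last row by showing that the exceptional ideals in Villena's theorem do not exist. This row contains the other two, because an associative algebra is a Jordan algebra under \(\frac12(xy+yx)\). It does not reduce to them. A Jordan algebra need not embed into an associative algebra. Even when it does, a discontinuous derivation has no evident extension to a \emph{complete} associative envelope.

\begin{theorem}
\label{thm:main-algebra}
Every derivation of a Jordan--Banach algebra leaves invariant the Jacobson radical and each primitive ideal.
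\end{theorem}

The natural setting for the proof is that of triple systems, which are recalled in Section~\ref{sec:order}. Theorem~\ref{thm:main-algebra} will be derived from the following statement.

\begin{theorem}
\label{thm:main}
Let \(D\) be a derivation of a Banach--Jordan triple system \(T\), and let \(P\) be an ideal of \(T\) such that \(T/P\) is semisimple. Then \(D(P)\subseteq P\).
\end{theorem}

We use neither Thomas's theorems nor the structure theory of prime Jordan systems. The proof ends with Sinclair's estimate, so we recall it here.

\begin{proof}[Sketch of proof of Theorem~\ref{thm:sinclair}]
Let \(\pi:A\to A/P\) be the quotient map and let \(w\in P\). The Leibniz rule gives \(\pi D^n(w^n)=n!\,(\pi Dw)^n\). Hence \(\norm{(\pi Dw)^n}\le\norm{D}^n\norm{w}^n/n!\), and \(\pi Dw\) is quasinilpotent. The set \(\pi D(P)\) is an ideal of the semisimple algebra \(A/P\), so it is zero.
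\end{proof}

To run this estimate for a discontinuous \(D\) we must first dispose of its separating ideal. Our plan for doing so resembles K.~Slutsky's proof \cite{Sl} that homomorphisms from completely metrizable groups into free products are continuous unless they land in a factor. That proof develops a construction of R.~M.~Dudley \cite{Du} and has three parts:
\begin{enumerate}[(i)]
\item the target carries an integer-valued length function;
\item one passes to a closed subgroup in which the kernel is dense;
\item one forms limits such as \(h_m=g_mh_{m+1}^{r_m}\), about which nothing is known except exact algebraic relations, and shows that the length function cannot respect these relations.
\end{enumerate}
Our length function is the least \(n\) with \(D^nx\notin P\). The recursion \(h_m=g_m+Wh_{m+1}\) produces a closed subspace in which elements of arbitrarily large length are dense. In this linear form the recursion is the classical stability lemma of N.~P.~Jewell and Sinclair \cite{JeS}. Inside that subspace we form lacunary series and show that they multiply term by term, up to errors of large length.

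The errors are infinite sums, and the length function is not continuous. In an associative algebra one could control such a sum by taking out a common factor. This is impossible in a Jordan system. Instead we rewrite the sum using bounded inner derivations applied to two fixed elements (Lemma~\ref{lem:infinite-sums}).

Section~\ref{sec:order} sets up the length function and proves that lemma. Section~\ref{sec:stable} constructs the closed subspace, and Section~\ref{sec:lacunary} deals with lacunary series. The main theorems and their corollaries are proved in Section~\ref{sec:main}.

\section{Order functions on Jordan triple systems}
\label{sec:order}

A \emph{Banach--Jordan triple system} is a Banach space \(T\) with a bounded complex-trilinear product such that \(\{x,y,z\}=\{z,y,x\}\) and
\begin{equation}
\label{eq:jordan}
\{a,b,\{x,y,z\}\}=\{\{a,b,x\},y,z\}-\{x,\{b,a,y\},z\}+\{x,y,\{a,b,z\}\}.
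\end{equation}
We scale the norm so that \(\norm{\{x,y,z\}}\le\norm x\norm y\norm z\), and we write \(Q_xy=\{x,y,x\}\) and \(L(x,y)z=\{x,y,z\}\). An \emph{ideal} is a subspace \(I\) with \(\{I,T,T\}+\{T,I,T\}\subseteq I\). A \emph{derivation} is a linear map \(D:T\to T\) with
\[ D\{x,y,z\}=\{Dx,y,z\}+\{x,Dy,z\}+\{x,y,Dz\}. \]
A Jordan algebra is a triple system under \(\{x,y,z\}=(xy)z+(zy)x-(xz)y\). A Jordan pair \((V^+,V^-)\) gives a triple system \(V^+\oplus V^-\), whose product has components \(\{x^{\pm},y^{\mp},z^{\pm}\}\). In both cases ideals and derivations remain ideals and derivations.

We need the following standard facts, for which see \cite[\S\S1--4]{Lo}.
\begin{enumerate}[(J1)]
\item For \(b\in T\) the product \(x\circ z=\{x,b,z\}\) makes \(T\) a Jordan algebra, the \emph{homotope} \(T^{(b)}\). It is power-associative, and we denote its powers by \(x^{(n,b)}\). If \(b\) is understood and \(x^n=x^{(n,b)}\), then
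\[ (Q_xQ_b)^m=Q_{x^m}Q_b,\qquad Q_{x^m}Q_b\,x^n=x^{2m+n}. \]
\item \(\{Q_au,b,Q_av\}=Q_a\{u,Q_ab,v\}\). By induction, \((Q_au)^{(n,b)}=Q_a\bigl(u^{(n,Q_ab)}\bigr)\).
\item The Jacobson radical consists of the elements that are quasi-invertible in every homotope. The system is \emph{semisimple} if its radical is zero.
\end{enumerate}
If \(\sum_n x^{(n,b)}\) converges absolutely, then \(x\) is quasi-invertible in \(T^{(b)}\). So in a semisimple Banach--Jordan triple system every \(x\ne0\) admits an element \(b\) with
\begin{equation}
\label{eq:semisimple}
\limsup_n\norm{x^{(n,b)}}^{1/n}>0.
\end{equation}

From here until the end of the proof of Theorem~\ref{thm:main} we fix \(T\), \(D\) and \(P\) as in that theorem. Let \(B=T/P\), and let \(\pi:T\to B\) be the quotient map.

The ideal \(P\) is closed. Indeed, let \(x\in\overline P\) and \(b\in T\). There is \(x'\) with \(\pi x'=\pi x\) and \(\norm{x'}\norm b<1\), so \(\pi x\) is quasi-invertible in \(B^{(\pi b)}\). Since \(b\) was arbitrary, \(\pi x=0\). Thus \(B\) is a semisimple Banach--Jordan triple system.

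\begin{definition}
For \(n\ge0\) put \(\theta_n(x)=\pi(D^nx)/n!\). The \emph{order} of \(x\in T\) is
\[ \ord x=\min\{n:\theta_n(x)\ne0\}, \]
with \(\ord x=\infty\) if there is no such \(n\).
\end{definition}

Note that \(P=\{x:\ord x\ge1\}\). The Leibniz rule reads
\begin{equation}
\label{eq:leibniz}
\theta_n\{x,y,z\}=\sum_{i+k+l=n}\{\theta_i(x),\theta_k(y),\theta_l(z)\}.
\end{equation}
Hence \(\ord(x+y)\ge\min(\ord x,\ord y)\) and \(\ord\{x,y,z\}\ge\ord x+\ord y+\ord z\).

By a \emph{monomial} we mean an iterated triple product of finitely many elements, called its entries and counted with multiplicity. A monomial with \(N\) entries in \(P\) has order at least \(N\). If \(\ord x\ge k\), then \eqref{eq:leibniz} also gives
\begin{equation}
\label{eq:powers}
\ord x^{(n,b)}\ge nk,\qquad \theta_{nk}\bigl(x^{(n,b)}\bigr)=\theta_k(x)^{(n,\pi b)}.
\end{equation}

The maps \(\theta_n\) may be discontinuous, so a convergent series with terms of large order could have a sum of small order. The next lemma describes series for which this does not happen.

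\begin{lemma}
\label{lem:infinite-sums}
Let \(a\) be a monomial with at least \(N\) entries in \(P\), and let \(b\in T\). If \((u_i)\) and \((v_i)\) are countable families in \(T\) with \(\sum_i\norm{u_i}\norm{v_i}<\infty\), then
\[ \ord\sum_i\{Q_au_i,b,v_i\}\ge N-1. \]
\end{lemma}

\begin{proof}
By \eqref{eq:jordan},
\[ [L(a,b),L(a,u)]=L(Q_ab,u)-L(a,\{b,a,u\}). \]
The left side changes sign when \(b\) and \(u\) are exchanged. Therefore
\[ L(Q_au,b)=2L(a,\{u,a,b\})-L(Q_ab,u). \]
Apply this to \(v_i\) with \(u=u_i\), use the symmetry of the product, and sum over \(i\). We obtain
\begin{equation}
\label{eq:two-derivations}
\sum_i\{Q_au_i,b,v_i\}=2\Delta_1(a)-\Delta_2(Q_ab),
\end{equation}
where \(\Delta_1=\sum_iL(v_i,\{u_i,a,b\})\) and \(\Delta_2=\sum_iL(v_i,u_i)\). Both series converge in operator norm.

Consider any operator \(\Delta=\sum_iL(v_i,u_i')\) with \(\sum_i\norm{u_i'}\norm{v_i}<\infty\), and put \(\Delta^{\#}=-\sum_iL(u_i',v_i)\). Summing \eqref{eq:jordan} gives
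\[ \Delta\{x,y,z\}=\{\Delta x,y,z\}+\{x,\Delta^{\#}y,z\}+\{x,y,\Delta z\}, \]
together with the same identity with \(\Delta\) and \(\Delta^{\#}\) exchanged. By induction, \(\Delta\) sends a monomial to a \emph{finite} sum of monomials, each of which differs from the original in one entry only. Both \(a\) and \(Q_ab\) have at least \(N\) entries in \(P\). So the right side of \eqref{eq:two-derivations} is a finite linear combination of monomials with at least \(N-1\) entries in \(P\).
\end{proof}

\section{Images of the separating ideal stabilize}
\label{sec:stable}

The \emph{separating space} of \(D\) is
\[ \Sep=\{x\in T:\text{there are \(x_n\to0\) with \(Dx_n\to x\)}\}. \]
It is a closed subspace, and the Leibniz rule shows that it is an ideal. We use the following consequence of the closed graph theorem \cite[Lemma 1.3]{Si76}: if \(R\) is a bounded operator from \(T\) to a Banach space, then
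\begin{equation}
\label{eq:closed-graph}
RD\text{ is continuous}\iff R(\Sep)=0.
\end{equation}

The next lemma is a case of the stability lemma of \cite{JeS}. We give the proof in the form of Dudley's recursion.

\begin{lemma}
\label{lem:stable}
Let \(s,y\in T\) and \(W=Q_sQ_y\). There is \(n\) such that the space \(H=\overline{W^n\Sep}\) satisfies \(\overline{WH}=H\).
\end{lemma}

\begin{proof}
Put \(H_n=\overline{W^n\Sep}\). Since \(\Sep\) is an ideal, \(\overline{WH_n}=H_{n+1}\subseteq H_n\). Suppose that all these inclusions are proper, and let \(q_n:T\to T/H_{n+1}\) be the quotient maps.

By the Leibniz rule, \(DW^m-W^mD\) is bounded for each \(m\). So \eqref{eq:closed-graph} shows that \(q_nDW^{n+1}\) is bounded, say with norm \(M_n\), while \(q_nDW^n\) is unbounded. Choose \(g_0,g_1,\dots\) inductively so that
\[ \norm{g_n}\le2^{-n}(1+\norm W)^{-n},\qquad
\norm{q_nDW^ng_n}\ge n+2M_n+\sum_{l<n}\norm{DW^lg_l}. \]
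The limits
\[ h_m=\lim_{n\to\infty}\bigl(g_m+W(g_{m+1}+W(\cdots+Wg_n)\cdots)\bigr) \]
exist. They satisfy \(\norm{h_m}\le2\) and \(h_m=g_m+Wh_{m+1}\). Thus \(h_0=\sum_{l\le n}W^lg_l+W^{n+1}h_{n+1}\), and
\[ \norm{Dh_0}\ge\norm{q_nDh_0}\ge\norm{q_nDW^ng_n}-\sum_{l<n}\norm{DW^lg_l}-2M_n\ge n \]
for every \(n\). This is impossible.
\end{proof}

\section{Calculations with lacunary series}
\label{sec:lacunary}

Let \(H\) be as in Lemma~\ref{lem:stable}, and suppose that \(s\in P\). Then the elements of order at least \(N\) are dense in \(H\), for every \(N\). In this section we show that all elements of \(H\) have infinite order. The contradiction will come from the following familiar fact.

For an infinite set \(\Lambda\) of positive integers, let \(\mathcal S(\Lambda)\) be the algebra of complex sequences \((c_n)_{n\in\Lambda}\) of polynomial growth, with pointwise operations. Its unit is denoted by \(\mathbf 1\).

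\begin{lemma}
\label{lem:no-character}
No unital homomorphism \(\psi:\mathcal S(\Lambda)\to\C\) of algebras vanishes on all finitely supported sequences.
\end{lemma}

\begin{proof}
Suppose that \(\psi\) does. Let \(c_n=n\) and \(\lambda=\psi(c)\). Put \(c_n'=(n-\lambda)^{-1}\) for \(n\ne\lambda\), and \(c'_n=0\) if \(n=\lambda\). The sequence \(c'\) is bounded, and \((c-\lambda\mathbf 1)c'\) differs from \(\mathbf 1\) in at most one place. Hence \(1=\psi(c-\lambda\mathbf 1)\psi(c')=0\).
\end{proof}

\begin{theorem}
\label{thm:infinite-order}
Let \(s\in P\), \(y\in T\) and \(W=Q_sQ_y\). If \(H\) is a closed subspace of \(T\) with \(\overline{WH}=H\), then \(\ord x=\infty\) for all \(x\in H\).
\end{theorem}

\begin{proof}
Suppose not. Let \(j<\infty\) be the least order of an element of \(H\), and fix \(x\in H\) of order \(j\). Put \(a_N=s^{(N,y)}\), which is a monomial with at least \(N\) entries in \(P\). By (J1), \(W^N=Q_{a_N}Q_y\). In particular, all elements of \(W^NT\) have order at least \(2N\).

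\medskip
\emph{Step 1: a lacunary expansion.} Each \(W^nH\) is a dense subspace of \(H\). Set \(X_0=0\) and \(R_0=2\). Given \(X_{n-1}\) and \(R_{n-1}\), choose
\[ X_n\in W^{n+j+1}H\quad\text{with}\quad\norm{x-X_n}\le\tfrac12R_{n-1}^{-(n+1)}, \]
and put \(x_n=X_n-X_{n-1}\). Then \(x_n\in W^{n+j}H\). So for \(1\le N\le n\) we can write \(x_n=Q_{a_N}u_{n,N}\) with \(u_{n,N}\in T\). Choose \(R_n\ge R_{n-1}\) so that \(R_n\ge\norm{u_{n,N}}\) for all these \(N\).

This construction gives \(x=\sum_nx_n\), where
\begin{equation}
\label{eq:lacunary}
x_n\in H,\qquad\ord x_n>j,\qquad\norm{x_n}\le R_{n-2}^{-n}\le2^{-n}\quad(n\ge2).
\end{equation}
The sum over the even indices and the sum over the odd indices both lie in \(H\), so one of them has order exactly \(j\). Let \(\Lambda\) be the corresponding set of indices, and put
\[ e=\theta_j\Bigl(\sum_{n\in\Lambda}x_n\Bigr)\ne0. \]
By \eqref{eq:semisimple} there is \(b\in T\) such that \(\limsup_p\norm{e^{(p,\pi b)}}^{1/p}>0\).

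For the rest of the proof, powers and the product \(\circ\) refer to \(T^{(b)}\) or \(B^{(\pi b)}\), and summation indices run over \(\Lambda\). For \(p\ge1\) and \(c\in\mathcal S(\Lambda)\) define
\[ F_p(c)=\sum_nc_nx_n^p,\qquad E_p(c)=\theta_{pj}\bigl(F_p(c)\bigr). \]
The series converges absolutely by \eqref{eq:lacunary}, and both expressions are linear in \(c\). By \eqref{eq:powers} and \eqref{eq:lacunary},
\begin{equation}
\label{eq:finite-support}
\ord F_p(c)>pj\quad\text{whenever \(c\) is finitely supported.}
\end{equation}
So \(E_p(c)\) is unchanged when finitely many terms of \(c\) are altered.

\medskip
\emph{Step 2: the off-diagonal terms.} We claim that if \(c_n=c_n'=0\) for all \(n<N\), then
\begin{equation}
\label{eq:off-diagonal}
\ord\bigl(F_p(c)\circ F_q(c')-F_{p+q}(cc')\bigr)\ge N-1.
\end{equation}
Since \(x_n^p\circ x_n^q=x_n^{p+q}\), the element in question equals
\[ \sum_{N\le m<n}c_mc_n'\{x_m^p,b,x_n^q\}+\sum_{N\le m<n}c_m'c_n\{x_m^q,b,x_n^p\}. \]
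The two sums have the same form, so it suffices to treat the first.

Write \(a=a_N\). By (J2), for \(m\ge N\) we have \(x_m^p=Q_au_m\), where
\[ u_m=u_{m,N}^{(p,Q_ab)},\qquad\norm{u_m}\le R_m^p\norm{Q_ab}^{p-1}. \]
Also \(\norm{x_n^q}\le R_{n-2}^{-n}\norm b^{q-1}\) for \(n\ge2\). If \(m<n\) both lie in \(\Lambda\), then \(m\le n-2\), and so \(R_m\le R_{n-2}\). Hence there are constants \(C\) and \(d\), independent of \(n\), such that
\[ \sum_{N\le m<n}\norm{c_mu_m}\,\norm{c_n'x_n^q}\le C\sum_{n\ge3}n^dR_{n-2}^{\,p-n}<\infty. \]
The last series converges because \(R_{n-2}\ge2\). Now apply Lemma~\ref{lem:infinite-sums} to the families \(c_mu_m\) and \(c_n'x_n^q\), indexed by the pairs \((m,n)\). This proves \eqref{eq:off-diagonal}.

\medskip
\emph{Step 3: the leading coefficients.} We show by induction on \(p\) that
\begin{equation}
\label{eq:order-F}
\ord F_p(c)\ge pj\quad\text{for all \(c\in\mathcal S(\Lambda)\).}
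\end{equation}
For \(p=1\) this holds because \(F_1(c)\in H\). Assume it for \(p\), and let \(N=(p+1)j+1\). By \eqref{eq:finite-support} we may suppose that \(c\) vanishes below \(N\). Let \(c'\) be the indicator of \(\{n\ge N\}\), so that \(cc'=c\). The product \(F_p(c)\circ F_1(c')\) has order at least \((p+1)j\). By \eqref{eq:off-diagonal}, so does \(F_{p+1}(c)\).

Next we claim that
\begin{equation}
\label{eq:product}
E_p(c)\circ E_q(c')=E_{p+q}(cc')
\end{equation}
for all \(p,q\ge1\) and \(c,c'\in\mathcal S(\Lambda)\). Neither side is affected by altering finitely many terms of \(c\) and \(c'\). So we may suppose that both vanish below \(N=(p+q)j+2\). By \eqref{eq:off-diagonal},
\[ E_{p+q}(cc')=\theta_{(p+q)j}\{F_p(c),b,F_q(c')\}. \]
By \eqref{eq:leibniz} and \eqref{eq:order-F}, the right side is \(\{E_p(c),\pi b,E_q(c')\}\), as claimed.

\medskip
\emph{Step 4: a character.} It follows from \eqref{eq:product} that the linear span of all the \(E_p(c)\) is an \emph{associative} and commutative subalgebra of \(B^{(\pi b)}\). Its closure \(\mathcal C\) is a commutative Banach algebra under an equivalent norm. The element \(e=E_1(\mathbf 1)\) has positive spectral radius in \(\mathcal C\), by the choice of \(b\). So there is a character \(\varphi\) of \(\mathcal C\) with \(\varphi(e)\ne0\).

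Define \(\psi(c)=\varphi(E_1(c))/\varphi(e)\). Then \(\psi\) is linear and \(\psi(\mathbf 1)=1\). It is multiplicative, because
\[ E_1(c)\circ E_1(c')=E_2(cc')=E_1(cc')\circ e. \]
It vanishes on finitely supported sequences by \eqref{eq:finite-support}. This contradicts Lemma~\ref{lem:no-character}.
\end{proof}

\begin{corollary}
\label{cor:separating}
Every element of \(\Sep\cap P\) has infinite order.
\end{corollary}

\begin{proof}
Suppose that \(s\in\Sep\cap P\) has finite order \(k\), and let \(\beta=\theta_k(s)\). By \eqref{eq:semisimple} there is \(y\in T\) such that \(\beta\) is not nilpotent in \(B^{(\pi y)}\). Put \(W=Q_sQ_y\), and take \(n\) and \(H\) from Lemma~\ref{lem:stable}. The element \(W^ns=s^{(2n+1,y)}\) lies in \(H\), and it has finite order by \eqref{eq:powers}. This contradicts Theorem~\ref{thm:infinite-order}.
\end{proof}

\section{Invariance of ideals under derivations}
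\label{sec:main}

It remains to show that the part of \(\Sep\) outside \(P\) does not interfere with Sinclair's estimate. Put
\[ I=\theta_1(P),\qquad I_k=\sum_{l=0}^k\theta_l(\Sep)\quad(k\ge0),\qquad I_{-1}=0. \]
Our aim is to prove that \(I=0\). Since \(\pi\) is onto, \eqref{eq:leibniz} shows that \(I\) is an ideal of \(B\). It also shows, by induction on \(k\), that every \(I_k\) is an ideal of \(B\).

\begin{lemma}
\label{lem:orthogonal}
\(I\cap I_k=0\) for all \(k\).
\end{lemma}

\begin{proof}
We argue by induction, the case \(k=-1\) being trivial. Let \(k\ge0\) and \(\beta\in I\cap I_k\). Write
\[ \beta=\theta_1(w)=\theta_k(x)+\beta',\qquad w\in P,\quad x\in\Sep,\quad\beta'\in I_{k-1}. \]
Fix \(b\in T\), and put \(m=k+1\) and \(u=w^{(m,b)}\). Then \(\ord u\ge m\) and \(\theta_m(u)=\beta^{(m,\pi b)}\).

We first check that \(\theta_{m+i}(u)\in I\) for \(0\le i\le k\). By \eqref{eq:leibniz}, this coefficient is a sum of monomials in which the \(m\) occurrences of \(w\) contribute entries \(\theta_{r_1}(w),\dots,\theta_{r_m}(w)\). Here all \(r_l\ge1\) and \(\sum_lr_l\le m+i<2m\). So some \(r_l\) equals \(1\), and the monomial has the entry \(\beta\in I\).

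Now let \(z=Q_uQ_bx\), which lies in \(\Sep\cap P\). Expand \(\theta_{2m+k}(z)\) by \eqref{eq:leibniz}. Every term has outer entries of the form \(\theta_{m+i}(u)\) with \(0\le i\le k\), and an entry \(\theta_l(x)\) with \(l\le k\). The terms with \(l<k\) lie in \(I\cap I_{k-1}=0\). Only one term has \(l=k\), so
\[ \theta_{2m+k}(z)=Q_{\theta_m(u)}Q_{\pi b}\,\theta_k(x)=Q_{\theta_m(u)}Q_{\pi b}\,\beta=\beta^{(2m+1,\pi b)}. \]
In the middle equality we used \(Q_{\theta_m(u)}Q_{\pi b}\beta'\in I\cap I_{k-1}=0\). The left side is zero by Corollary~\ref{cor:separating}. Thus \(\beta\) is nilpotent in every homotope of \(B\), and \(\beta=0\) by \eqref{eq:semisimple}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(Z_0\) be the linear span of \(\bigcup_{l\ge0}D^l\Sep\). Let \(Z\) be its closure and \(q:T\to T/Z\) the quotient map. The map \(qD\) is continuous by \eqref{eq:closed-graph}. It vanishes on \(Z_0\), hence on \(Z\). So there is a bounded operator \(\widetilde D\) on \(T/Z\) with \(qD=\widetilde Dq\).

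Take \(w\in P\) and \(b\in T\), and put \(\omega=\pi Dw\in I\) and \(U=Q_\omega Q_{\pi b}\). By Lemma~\ref{lem:orthogonal}, \(U(I_k)\subseteq I\cap I_k=0\) for all \(k\). Since \(\pi(Z_0)=\bigcup_kI_k\), the bounded operator \(U\pi\) vanishes on \(Z\). Therefore
\[ \norm{U\pi v}\le\norm U\,\norm{qv}\quad\text{for all \(v\in T\).} \]
Apply this to \(v=D^n\bigl(w^{(n,b)}\bigr)\). By \eqref{eq:powers}, \(\pi v=n!\,\omega^{(n,\pi b)}\). Using (J1) we get
\[ n!\,\norm{\omega^{(n+2,\pi b)}}\le\norm U\,\norm{\widetilde D}^n\norm w^n\norm b^{n-1}. \]
Hence \(\norm{\omega^{(n,\pi b)}}^{1/n}\to0\). As \(b\) was arbitrary, \eqref{eq:semisimple} gives \(\omega=0\), that is, \(Dw\in P\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-algebra}]
Let \(P\) be a primitive ideal of the Jordan--Banach algebra \(J\), or let \(P=\Rad J\). Then the Jordan algebra \(J/P\) has zero Jacobson radical \cite{HM}. By McCrimmon's theorem \cite{Mc}, the radical of a Jordan algebra consists of the elements that are quasi-invertible in every homotope. So \(J/P\) is semisimple as a triple system, and Theorem~\ref{thm:main} applies.
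\end{proof}

We finish with three consequences. The first contains the Jordan forms of the range theorem of Singer and Wermer and of the Kleinecke--Shirokov theorem, without any continuity assumption. We write \(L_a\) for multiplication by \(a\).

\begin{corollary}
Let \(D\) be a derivation of a Jordan--Banach algebra \(J\).
\begin{enumerate}[(i)]
\item \(\chi\circ D=0\) for every character \(\chi:J\to\C\).
\item The separating space of \(D\) is contained in \(\Rad J\).
\item If \(L_a\) commutes with \(L_{Da}\), then \(Da\) is quasinilpotent.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) By Theorem~\ref{thm:main}, \(D\) induces a derivation of \(J/\ker\chi=\C\), and this derivation is zero.

(ii) By Theorem~\ref{thm:main-algebra}, \(D\) induces a derivation of \(J/\Rad J\). It is continuous by Theorem~\ref{thm:villena}(i). Now use \eqref{eq:closed-graph}.

(iii) Spectra do not change on passing to \(J/\Rad J\), so as in (ii) we may assume that \(D\) is bounded. The commutator \([D,L_a]=L_{Da}\) commutes with \(L_a\). It is therefore quasinilpotent, by the Kleinecke--Shirokov theorem for bounded operators. Finally, \((Da)^{n+1}=L_{Da}^n(Da)\).
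\end{proof}

A \emph{Jordan derivation} of an associative algebra is a linear map with \(D(x^2)=(Dx)x+x(Dx)\). Every derivation is one, but the converse fails in general.

\begin{corollary}
Every Jordan derivation of a Banach algebra \(A\) leaves each primitive ideal of \(A\) invariant.
\end{corollary}

\begin{proof}
A Jordan derivation is a derivation of the triple product \(\frac12(xyz+zyx)\). Let \(P\) be primitive, and let \(x\in A/P\) be nonzero. There is \(b\in A/P\) such that \(xb\) has the spectral value \(1\). Then \(x\) is not quasi-invertible in the homotope at \(b\). So \(A/P\) is a semisimple triple system, and Theorem~\ref{thm:main} applies.
\end{proof}

The last corollary needs Theorem~\ref{thm:main} for Jordan pairs, and not only for Jordan algebras.

\begin{corollary}
Let \(\mathcal L=\bigoplus_{|i|\le n}\mathcal L_i\), with \(n\ge1\), be a Banach--Lie algebra graded by closed subspaces. Let \(P\) be a graded ideal such that \(\mathfrak g=\mathcal L/P\) is finite-dimensional and simple, and \(\mathfrak g_n\ne0\). Then every derivation of \(\mathcal L\) leaves \(P\) invariant.
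\end{corollary}

\begin{proof}
A derivation is a finite sum of homogeneous derivations, so let \(D\) be homogeneous. With \(\pi:\mathcal L\to\mathfrak g\) the quotient map, \(\pi D(P)\) is a graded ideal of \(\mathfrak g\). Suppose it is nonzero, and hence equal to \(\mathfrak g\).

Assume first that \(D\) has nonzero degree, so that it is nilpotent. Choose \(h,e\in\mathfrak g\) with \([h,e]=e\ne0\), and \(w,w'\in P\) with \(\pi Dw=h\) and \(\pi Dw'=e\). The Leibniz rule gives
\[ \pi D^{N+1}\bigl((\ad w)^Nw'\bigr)=(N+1)!\,e\ne0 \]
for all \(N\). This contradicts the nilpotence of \(D\).

Now assume that \(D\) has degree zero. Then it restricts to a derivation of the Jordan pair \((\mathcal L_n,\mathcal L_{-n})\), whose product is \([[x,y],z]\). A nonzero \(x\in\mathfrak g_{\pm n}\) is nilpotent. The Jacobson--Morozov theorem gives \(y\in\mathfrak g\) with \([[x,y],x]=x\), and on taking a homogeneous component we may assume \(y\in\mathfrak g_{\mp n}\). Thus \(x\) is a nonzero idempotent of a homotope, and the quotient pair \((\mathfrak g_n,\mathfrak g_{-n})\) is semisimple. By Theorem~\ref{thm:main}, \(D(P\cap\mathcal L_n)\subseteq P\). So \(\pi D(P)\) has zero component in degree \(n\), although \(\mathfrak g_n\ne0\). This is again a contradiction.
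\end{proof}

\begin{remark}
We do not know whether the grading can be omitted from the last corollary. The obstacle is that we have no analogue of Lemma~\ref{lem:infinite-sums} for general Lie algebras.
\end{remark}

\end{document}
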